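\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathcal H_\nu}
\newcommand{\Mn}{\mathcal M_\nu}
\newcommand{\m}{\mathbf m}
\newcommand{\Pm}{\mathcal P_{\m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sharp boundary restriction]
{Sharp boundary restriction of holomorphic representations
and Strichartz inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

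\keywords{Highest weight representations, Wallach set, bounded symmetric
domains, Shilov boundary, Jack polynomials, Fourier extension,
Strichartz inequality, sharp constants}

\begin{abstract}
Let $\D$ be an irreducible bounded symmetric domain of dimension $d$,
rank $r$ and multiplicities $a,b$, with Shilov boundary $S$. Let $\Hn$ be
the analytic continuation of the scalar holomorphic discrete series.
For $0<\nu<d/r$ in the Wallach set, restriction to $S$ intertwines $\Hn$
with $L^q(S)$, $q=2d/(r\nu)$. We prove that if $a\le 2+2b$ this map has
norm one for all such $\nu$, that the extremal functions are the
reproducing kernels, and that the inequality is stable. This covers the
unit balls, the domains of rectangular and of symmetric matrices, and all
domains not of tube type. It gives the sharp Fourier extension inequality
for the cones of positive semidefinite real or complex matrices of any
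size and rank, where the exponent is in general not an even integer.
We prove the same result for the minimal holomorphic representation of
$SO_0(2,5)$. This establishes Foschi's conjecture on the sharp Strichartz
inequality for the half-wave equation in $\R^{1+4}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D=G/K$ be an irreducible bounded symmetric domain of dimension $d$
and rank $r$. The Hilbert spaces $\Hn$ with reproducing kernel
$h(z,w)^{-\nu}$ carry unitary projective representations of $G$ for all
$\nu$ in the Wallach set. For large $\nu$ they are weighted Bergman spaces,
and $\nu=d/r$ gives the Hardy space. For smaller $\nu$ one gets spaces of
Dirichlet type and finally, at the discrete Wallach points, spaces of
solutions of differential equations such as the wave equation.

These representations can be studied by restricting the functions to a
totally real submanifold \cite{OO}. For a real form $H/L$ inside $\D$,
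Zhang \cite{Z} analysed the restriction by combining the
Faraut--Kor\'anyi norm formula with recurrence relations for Jack
polynomials; see also \cite{Ner} for small $\nu$. Such a restriction keeps
only the symmetry of the subgroup $H$. In this paper we restrict to the
Shilov boundary $S$, which is a totally real submanifold when $\D$ is of
tube type, and which is invariant under all of $G$. The restriction is then
equivariant for the whole group, but the invariant norm on the target is
no longer an $L^2$-norm. It is the norm of $L^q(S)$ with $q=2d/(r\nu)$,
taken with respect to the $K$-invariant probability measure. The basic
question is whether
\begin{equation}\label{main}
\|f\|_{L^q(S)}\le \|f\|_{\Hn},\qquad q=\frac{2d}{r\nu},\quad
0<\nu<\frac dr .
\end{equation}
Equality holds for the reproducing kernels, so the constant cannot be
smaller.

When $q$ is an even integer, \eqref{main} follows by multiplying
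reproducing kernels, as in Burbea \cite{Bur}. For other exponents it
contains two well-known problems. On the unit disc it was conjectured in
\cite{BOSZ} and proved by Llinares \cite{Ll}, who used Kulikov's theorem
\cite{Ku} and hence the isoperimetric inequality in the hyperbolic plane.
On the Lie ball of dimension $s+1$, at the first nonzero Wallach point,
\eqref{main} is the sharp form of the inequality of Strichartz \cite{Str}
for the half-wave equation in $\R^{1+s}$. Foschi \cite{Fo} proved it for
$s=2,3$, where $q=6,4$, and the statement for general $s$ is known as
Foschi's conjecture. In every dimension maximizers exist \cite{Ra} and the
conjectured ones are local maximizers \cite{GN}. The survey \cite{NOT}
describes the problem and the role of even exponents in it.

We prove \eqref{main} for \emph{every} $\nu\in(0,d/r)$ in the Wallach set,
provided that the multiplicities of $\D$ satisfy
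$$
a\le 2+2b
$$
(Theorem \ref{thm-main}). This includes all domains of the groups
$SU(r,r+b)$, $Sp(r,\R)$, $SO^*(4r+2)$ and $E_{6(-14)}$. The only extremal
functions are the multiples of reproducing kernels, and the difference of
the squares of the two sides controls the squared distance to them. In the
tube realization we obtain the sharp constant and all maximizers for the
Fourier extension operator of the cone of positive semidefinite
$r\times r$ matrices of rank $k$, $1\le k<r$. Here
$$
q=\frac{2(r+1)}k\quad\text{for real matrices},\qquad
q=\frac{2r}k\quad\text{for complex matrices}
$$
(Theorem \ref{thm-fourier}).

The Lie balls satisfy $a\le2+2b$ only for $s\le3$. With an additional
argument we also settle the case $s=4$ of Foschi's conjecture
(Theorems \ref{thm-so25} and \ref{thm-wave}). The result is
\begin{equation}\label{wave-intro}
\int_{\R^{1+4}}\big|e^{it\sqrt{-\Delta}}u_0\big|^{10/3}\,dt\,dy
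\le \frac{1}{3(2\pi)^{1/3}}\,\|u_0\|_{\dot H^{1/2}(\R^4)}^{10/3},
\end{equation}
with equality only for $\widehat{u_0}(\eta)=e^{-|\eta|}/|\eta|$ and its
images under the symmetries. To our knowledge the sharp constant for the
light cone was not known before for any exponent other than an even
integer.

The proof starts by moving a nearly extremal $f$ by an element of $G$, so
that $|f|^q$ has centre of mass zero. We then test the second variation
against the multipliers $Az_j+B\bar z_j$. This strategy is due to Frank and
Lieb \cite{FL}, who used it for the Hardy--Littlewood--Sobolev inequality
on spheres; the centring goes back to Hersch \cite{He}. In our setting the
products $z_jf$ and $\bar z_jf$ need not belong to $\Hn$, so they cannot
serve as variations. We construct instead operators $E_j$, $F_j$ on $\Hn$
such that on $S$
$$
\sum_j\bar z_jE_jf=\alpha f,\qquad \sum_j z_jF_jf=\beta f,
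$$
where $\alpha$ and $\beta$ are scalar on each $K$-type. The right hand
sides are again in $\Hn$, so the Euler--Lagrange equation applies to them.
What remains is a family of inequalities that are \emph{linear} in the
squared norms of the $K$-components of $f$. The eigenvalues of $\alpha$
come from the Jack recurrence coefficients used in \cite[Section 6]{Z},
and we sum them in closed form.

We do not settle \eqref{main} on all domains. The remaining cases, among
them Foschi's conjecture for $s\ge5$, are listed in Appendix 2. For
contractive inequalities in the Bergman range of the parameter we refer to
\cite{Ku} and \cite{Ka}; those results are not used here.

Section 2 collects the facts we need on bounded symmetric domains. In
Section 3 we prove that the restriction is bounded and that functions can
be centred. The operators $E_j$, $F_j$ are constructed in Section 4, and
the variational inequalities are derived in Section 5. Up to this point
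$\D$ is arbitrary. The sharp inequalities are proved in Sections 6 and 7
and transferred to the tube realization in Section 8. The constants are
computed in Appendix 1.

The following notation is used throughout.
\begin{itemize}
\item $r,a,b,d$: the rank, multiplicities and dimension of $\D$.
\item $\theta=a/2$ and $n=d/r=1+b+\theta(r-1)$.
\item $p=n/\nu$ and $q=2p$.
\item $\sigma$: the $K$-invariant probability measure on $S$;
$\|\cdot\|_{L^q}$ is the norm of $L^q(S,\sigma)$.
\item $\|\cdot\|_\nu$, $\langle\cdot,\cdot\rangle_\nu$: the norm and inner
product of $\Hn$; $\|\cdot\|_{\mathcal F}$: the Fock norm.
\item $\m=(m_1,\dots,m_r)$: a signature, that is, integers
$m_1\ge\dots\ge m_r\ge0$. We put $|\m|=\sum m_i$ and
$x_i=m_i-\theta(i-1)$. The tuples $\m^i$ and $\m_i$ are obtained by
increasing, respectively decreasing, $m_i$ by one.
\item $\Mn=\{c\,h(\cdot,w)^{-\nu}:c\in\C,\ w\in\D\}$.
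\end{itemize}

\section{Bounded symmetric domains and the Wallach set}

The material in this section is known; see \cite{Lo}, \cite{FK} and
\cite{FKb}.

We realize $\D$ as the open unit ball, for the spectral norm $|\cdot|_*$,
of a Jordan triple $\C^d$. The group $G$ is the identity component of its
automorphism group and $K$ is the stabilizer of $0$. The $K$-invariant inner
product $(z,w)=\sum z_j\bar w_j$ is normalized so that minimal tripotents
have length one. If $r=1$ we put $a=2$ and $b=d-1$. Fix a frame
$u_1,\dots,u_r$, let $e=u_1+\dots+u_r$, and let $K_e$ be the stabilizer of
$e$ in $K$. Then $S=Ke$, and so
\begin{equation}\label{sphere}
\sum_{j=1}^d|z_j|^2=r,\qquad z\in S .
\end{equation}

Let $h(z,w)=1-(z,w)+\cdots$ be the Jordan triple determinant. It is a
polynomial of degree $r$ in $z$ and in $\bar w$, and it does not vanish
when $|z|_*|w|_*<1$. Hence for fixed $z,w$ we can write
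\begin{equation}\label{factor}
h(tz,w)=\prod_{i=1}^r(1-\gamma_it),\qquad |\gamma_i|\le|z|_*|w|_* .
\end{equation}
For $w\in\D$ we have $0<h(w,w)\le1-|w|_*^2$.

Each $g\in G$ extends holomorphically to a neighbourhood of $\overline\D$
and preserves $S$. The image of $\sigma$ under $g$ is
$g_*\sigma=P(g0,\cdot)\,\sigma$, where
$$
P(w,z)=\Big(\frac{h(w,w)}{|h(z,w)|^2}\Big)^{n},\qquad w\in\D,\ z\in S,
$$
is the Poisson kernel \cite{Ko}. It follows that
\begin{equation}\label{cocycle}
P(gw,gz)=P(w,z)\,P(g0,gz).
\end{equation}

Put $(\lambda)_\m=\prod_{i=1}^r\prod_{k=0}^{m_i-1}(\lambda-\theta(i-1)+k)$,
so that
\begin{equation}\label{poch}
(\lambda)_{\m^i}=(\lambda+x_i)\,(\lambda)_\m .
\end{equation}
The decomposition in the next theorem is due to Hua and Schmid. All the
statements can be found in Faraut and Kor\'anyi \cite{FK}.

\begin{theorem}\label{thm-FK}
The polynomials on $\C^d$ are the direct sum of pairwise inequivalent
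irreducible $K$-modules $\Pm$, indexed by the signatures and homogeneous
of degree $|\m|$. The $K_e$-invariant elements of $\Pm$ are the multiples
of one polynomial $\phi_\m$ with $\phi_\m(e)=1$. If $K_\m$ is the
reproducing kernel of $\Pm$ for the Fock norm, then
$$
h(z,w)^{-\lambda}=\sum_\m(\lambda)_\m K_\m(z,w),\qquad
\lambda\in\C,\quad |z|_*|w|_*<1 .
$$
Moreover $\|f\|_{L^2}^2=\|f\|_{\mathcal F}^2/(n)_\m$ for $f\in\Pm$.
\end{theorem}

We write $f_\m$ for the component of $f$ in $\Pm$. The function
$\phi_\m(y_1u_1+\dots+y_ru_r)=\Omega_\m(y)$ is the Jack polynomial with
parameter $1/\theta$, normalized by $\Omega_\m(1,\dots,1)=1$. It satisfies
the Pieri formula (\cite[Chapter VI]{Ma}; in this normalization see
\cite[Section 6]{Z})
\begin{equation}\label{pieri}
(y_1+\dots+y_r)\,\Omega_\m=\sum_{i=1}^rc_\m(i)\,\Omega_{\m^i},\qquad
c_\m(i)=\prod_{l\ne i}\frac{x_i-x_l+\theta}{x_i-x_l}.
\end{equation}
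The coefficient $c_\m(i)$ is nonnegative, and it vanishes if $\m^i$ is not
a signature. Terms indexed by tuples that are not signatures are always
omitted.

The Wallach set $\{0,\theta,\dots,(r-1)\theta\}\cup((r-1)\theta,\infty)$
consists of those $\nu$ for which all $(\nu)_\m\ge0$. For such $\nu$ the
space $\Hn$ with reproducing kernel $h(z,w)^{-\nu}$ is the Hilbert sum of
the $\Pm$ with $(\nu)_\m>0$, and
\begin{equation}\label{norm}
\|f\|_\nu^2=\sum_\m\frac{\|f_\m\|_{\mathcal F}^2}{(\nu)_\m}
=\sum_\m\frac{(n)_\m}{(\nu)_\m}\,\|f_\m\|_{L^2}^2 .
\end{equation}
For $g\in G$ and $w=g0$ the operator
\begin{equation}\label{action}
\pi_\nu(g)f(z)=h(w,w)^{\nu/2}\,h(z,w)^{-\nu}f(g^{-1}z)
\end{equation}
is unitary on $\Hn$, and these operators form a projective representation.
The set $\Mn$ is the orbit of the constant functions.

From now on $\nu$ is in the Wallach set and $0<\nu<n$. Thus $p=n/\nu>1$
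and $q=2p>2$.

\section{Restriction to the Shilov boundary}

We first show that \eqref{main} holds with some constant. The proof is the
interpolation argument of Stein and Strichartz \cite{Str}.

\begin{proposition}\label{bounded}
Restriction of polynomials to $S$ extends to a bounded operator
$R:\Hn\to L^q(S)$.
\end{proposition}

\begin{proof}
For $0<t<1$ and $\varphi\in L^2(S)$ put
$$
T_\lambda\varphi(z)=\int_Sh(tz,w)^{-\lambda}\varphi(w)\,d\sigma(w)
=\sum_\m t^{|\m|}\frac{(\lambda)_\m}{(n)_\m}\,\varphi_\m(z),
$$
where $\varphi_\m$ is the orthogonal projection of $\varphi$ on $\Pm$. By
\eqref{factor} we have $|\arg h(tz,w)|\le r\pi/2$. Hence for real $y$ the
norm of $T_{iy}:L^1\to L^\infty$ is at most $e^{r\pi|y|/2}$. Since
$n-\theta(i-1)\ge1$ for $i\le r$,
$$
\frac{|(n+iy)_\m|}{(n)_\m}\le\prod_{k\ge1}\Big(1+\frac{y^2}{k^2}\Big)^{r/2}
\le e^{r\pi|y|/2},
$$
so the same bound holds for $T_{n+iy}:L^2\to L^2$. By Stein's
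interpolation theorem \cite{St}, $T_\nu:L^{q'}\to L^q$ is bounded
uniformly in $t$, where $1/q+1/q'=1$. Letting $t\to1$ in
$\langle T_\nu\varphi,\varphi\rangle$ gives
$$
\sum_\m\frac{(\nu)_\m}{(n)_\m}\|\varphi_\m\|_{L^2}^2
\le C\|\varphi\|_{L^{q'}}^2 .
$$
By \eqref{norm} and the Cauchy--Schwarz inequality, every polynomial
$f\in\Hn$ satisfies
$|\int f\bar\varphi\,d\sigma|\le C^{1/2}\|f\|_\nu\|\varphi\|_{L^{q'}}$.
The claim follows by duality.
\end{proof}

We write $f$ also for the boundary function $Rf$. Since $\nu q=2n$,
formula \eqref{action} gives
\begin{equation}\label{push}
|\pi_\nu(g)f|^q\,\sigma=g_*\big(|f|^q\,\sigma\big).
\end{equation}
This is clear for polynomials, because $\pi_\nu(g)f$ is then holomorphic
near $\overline\D$, and it extends to $\Hn$ by continuity. In particular
both sides of \eqref{main} are $G$-invariant.

\begin{definition}
A function $f\in\Hn$ is \emph{centred} if $\int_Sz_j|f|^q\,d\sigma=0$ for
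$j=1,\dots,d$.
\end{definition}

\begin{lemma}\label{centre}
For every $f\in\Hn$ there is $g\in G$ such that $\pi_\nu(g)f$ is centred.
\end{lemma}

\begin{proof}
We may assume that $\rho=|f|^q\sigma$ is a probability measure. Put
$$
\Phi_\rho(w)=\int_S\log\frac{|h(z,w)|^2}{h(w,w)}\,d\rho(z),\qquad w\in\D .
$$
We claim that $\Phi_\rho(w)\to\infty$ as $|w|_*\to1$. For $z\in S$,
\eqref{factor} gives
$$
\big(h(w,w)/2\big)^r\le(1-|w|_*)^r\le|h(z,w)|\le2^r .
$$
The measure $\sigma$ is invariant under $z\mapsto e^{it}z$, so
\eqref{factor} also gives $\int\log|h(z,w)|\,d\sigma(z)=0$. Therefore the
set $Z_w=\{z\in S:\log|h(z,w)|<-M\}$ has $\sigma(Z_w)\le r(\log2)/M$. As
$\rho$ is absolutely continuous, we can choose $M>0$ such that
$\rho(Z_w)\le1/(4r)$ for all $w$. Then
$$
\Phi_\rho(w)\ge\log\frac1{h(w,w)}-2M-\frac12\log\frac2{h(w,w)},
$$
which proves the claim.

So $\Phi_\rho$ has a minimum at some $w_0$. Choose $g$ with $gw_0=0$. By
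\eqref{cocycle}, $\Phi_{g_*\rho}(gw)-\Phi_\rho(w)$ is independent of $w$.
Hence $\Phi_{g_*\rho}$ has a minimum at $0$. Since
$\Phi_{g_*\rho}(w)=-2\re\int(z,w)\,d(g_*\rho)(z)+O(|w|_*^2)$, the lemma
follows from \eqref{push}.
\end{proof}

\section{Raising and lowering operators}

The Pieri formula has the following pointwise form on $S$.

\begin{lemma}\label{contract}
Let $f\in\Pm$. Then $z_jf\in\bigoplus_i\mathcal P_{\m^i}$ and
$\partial_jf\in\bigoplus_i\mathcal P_{\m_i}$. For each $i$,
\begin{equation}\label{contr}
\sum_{j=1}^d\bar z_j\,(z_jf)_{\m^i}=c_\m(i)\,f\quad\text{on }S,\qquad
\sum_{j=1}^d\|(z_jf)_{\m^i}\|_{L^2}^2=c_\m(i)\,\|f\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
For any signature $\m'$ the map $f\mapsto\sum_j\bar z_j(z_jf)_{\m'}$ from
$\Pm$ to $C(S)$ is $K$-equivariant. By Theorem \ref{thm-FK} and Frobenius
reciprocity, $\Pm$ occurs exactly once in $C(S)=C(K/K_e)$. So the map is
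multiplication by a scalar $c(\m')$. Taking $f=\phi_\m$ and $z=e$ we find
$$
c(\m')=\big((\cdot,e)\,\phi_\m\big)_{\m'}(e).
$$
The polynomial $(z,e)\phi_\m(z)$ is $K_e$-invariant, so it equals
$\sum_{\m'}c(\m')\phi_{\m'}$. Restricting it to the span of the frame and
comparing with \eqref{pieri}, we see that $c(\m^i)=c_\m(i)$ and that all
other $c(\m')$ vanish.

Multiplying by $\bar f$ and integrating over $S$ gives
$\sum_j\|(z_jf)_{\m'}\|_{L^2}^2=c(\m')\|f\|_{L^2}^2$. This proves
\eqref{contr} and the statement on $z_jf$. The statement on $\partial_jf$
follows, since $\partial_j$ is the adjoint of $z_j$ for the Fock inner
product.
\end{proof}

\begin{definition}
Let $f\in\Pm$ with $(\nu)_\m>0$. We put
$$
E_jf=\sum_{i=1}^r\frac{\nu+x_i}{n+x_i}\,(z_jf)_{\m^i},\qquad
F_jf=\frac{\partial_jf}{\nu+|\m|-1},
$$
and $\alpha f=\alpha_\m f$, $\beta f=\beta_\m f$, where
$$
\alpha_\m=\sum_{i=1}^rc_\m(i)\,\frac{\nu+x_i}{n+x_i},\qquad
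\beta_\m=\frac{|\m|}{\nu+|\m|-1}.
$$
For $\m=0$ it is understood that $F_jf=0$ and $\beta_0=0$.
\end{definition}

Note that $n+x_i\ge1+b$. If $\m^i$ is a signature, then $\nu+x_i\ge0$ by
\eqref{poch}, with equality exactly when $\mathcal P_{\m^i}$ is not
contained in $\Hn$. Thus $E_jf\in\Hn$ also at the discrete Wallach points.
Likewise $F_jf\in\Hn$, because $(\nu)_{\m_i}$ is a factor of $(\nu)_\m$.

\begin{lemma}\label{closed}
We have $0\le\alpha_\m\le r$, $\alpha_0=r/p$, and
$$
\alpha_\m=r-\frac{n-\nu}{\theta}
\Big(1-\prod_{i=1}^r\Big(1-\frac\theta{n+x_i}\Big)\Big).
$$
\end{lemma}

\begin{proof}
The $x_i$ are distinct, and comparison of residues shows that
$$
\prod_{i=1}^r\Big(1-\frac\theta{\lambda+x_i}\Big)
=1-\theta\sum_{i=1}^r\frac{c_\m(i)}{\lambda+x_i}.
$$
The coefficient of $1/\lambda$ at infinity gives $\sum_ic_\m(i)=r$, and
hence $0\le\alpha_\m\le r$. It also gives
$\alpha_\m=r-(n-\nu)\sum_ic_\m(i)/(n+x_i)$, and the formula follows by
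taking $\lambda=n$. For $\m=0$ only $c_0(1)=r$ is nonzero, so
$\alpha_0=r\nu/n$.
\end{proof}

\begin{proposition}\label{EF}
The operators $E_j,F_j,\alpha,\beta$ extend to bounded operators on $\Hn$.
For all $f\in\Hn$ we have, almost everywhere on $S$,
\begin{equation}\label{EF1}
\sum_j\bar z_j\,E_jf=\alpha f,\qquad \sum_jz_j\,F_jf=\beta f,
\end{equation}
and moreover
\begin{equation}\label{EF2}
\sum_j\|E_jf\|_\nu^2=\langle\alpha f,f\rangle_\nu,\qquad
\sum_j\|F_jf\|_\nu^2\le\langle\beta f,f\rangle_\nu .
\end{equation}
\end{proposition}

\begin{proof}
Let first $f\in\Pm$. Then \eqref{EF1} follows from \eqref{contr} and
Euler's identity. Put $w_i=(\nu+x_i)/(n+x_i)$. If $w_i>0$, then
\eqref{poch}, \eqref{norm} and \eqref{contr} give
$$
\sum_j\|(z_jf)_{\m^i}\|_\nu^2=\frac{c_\m(i)}{w_i}\,\|f\|_\nu^2 .
$$
Multiplying by $w_i^2$ and summing over $i$ we get the first part of
\eqref{EF2}.

For $\m\ne0$ we have $(\nu)_\m/(\nu)_{\m_i}=\nu+x_i-1\le\nu+|\m|-1$.
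Also $\sum_j\|\partial_jf\|_{\mathcal F}^2=|\m|\,\|f\|_{\mathcal F}^2$.
Hence
$$
\sum_j\|\partial_jf\|_\nu^2\le|\m|\,(\nu+|\m|-1)\,\|f\|_\nu^2,
$$
which is the second part of \eqref{EF2}.

The Hermitian forms in \eqref{EF2} are $K$-invariant, so different $\Pm$
are orthogonal for them. Thus \eqref{EF1} and \eqref{EF2} hold for all
polynomials in $\Hn$. The numbers $\alpha_\m$ and $\beta_\m$ are bounded,
so all four operators are bounded. The relations extend to $\Hn$ by
Proposition \ref{bounded}.
\end{proof}

\section{The second variation: Some general results}

Put
$$
\mu=\sup\{\|f\|_{L^q}^q:\ \|f\|_\nu=1\}.
$$
Then $1\le\mu<\infty$, and \eqref{main} says that $\mu=1$. A
\emph{maximizing sequence} is a sequence of unit vectors along which
$\|f\|_{L^q}^q\to\mu$. We suppress the index of the sequence, and $o(1)$
denotes a quantity tending to zero along it. By Lemma \ref{centre}, centred
maximizing sequences exist. We shall not need to know in advance that the
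supremum is attained.

Consider the nonnegative function
$$
\mathcal D(f)=\mu\|f\|_\nu^q-\|f\|_{L^q}^q
$$
on the real Hilbert space underlying $\Hn$. Since $q>2$, the real Hessian
of $|\zeta|^q$ on $\C$ is continuous and homogeneous of degree $q-2$. So
for every $\epsilon>0$ its values at $\zeta$ and $\zeta'$ differ by at most
$\epsilon|\zeta|^{q-2}+C_\epsilon|\zeta-\zeta'|^{q-2}$. By H\"older's
inequality and Proposition \ref{bounded}, $\mathcal D$ is therefore of
class $C^2$, and $\mathcal D''$ is bounded and uniformly continuous on
bounded sets. For $\|f\|_\nu=1$,
\begin{align}
\tfrac1q\mathcal D'(f)v&=\mu\re\langle v,f\rangle_\nu
-\re\int_S|f|^{q-2}\bar f\,v\,d\sigma,\label{D1}\\
\tfrac1q\mathcal D''(f)(v,v)&=\mu\|v\|_\nu^2
+\mu(q-2)\big(\re\langle v,f\rangle_\nu\big)^2-Q_f(v).\label{D2}
\end{align}
Here, writing $f=|f|\omega$ on $S$ with $|\omega|=1$,
$$
Q_f(v)=\int_S|f|^{q-2}
\Big((q-1)(\re\bar\omega v)^2+(\im\bar\omega v)^2\Big)\,d\sigma .
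$$

\begin{lemma}\label{variation}
Along any maximizing sequence the following hold, uniformly in $v\in\Hn$.
First,
\begin{equation}\label{EL}
\re\int_S|f|^{q-2}\bar f\,v\,d\sigma
=\mu\re\langle v,f\rangle_\nu+o(1)\|v\|_\nu .
\end{equation}
Second, if $\psi\in L^\infty(S)$ and $\int|f|^q\re\psi\,d\sigma=0$, then
\begin{multline}\label{dual}
\Big(\re\int_S|f|^{q-2}\bar f\,\bar\psi\,v\,d\sigma\Big)^2\\
\le(\mu+o(1))\,\|v\|_\nu^2
\int_S|f|^q\Big(\frac{(\re\psi)^2}{q-1}+(\im\psi)^2\Big)d\sigma .
\end{multline}
\end{lemma}

\begin{proof}
Let $\|v\|_\nu=1$ and $0<t<1$. By Taylor's formula,
\begin{gather*}
0\le\mathcal D(f\pm tv)\le\mathcal D(f)\pm t\,\mathcal D'(f)v+Ct^2,\\
0\le\mathcal D(f+tv)+\mathcal D(f-tv)
\le2\mathcal D(f)+t^2\mathcal D''(f)(v,v)+t^2\epsilon(t),
\end{gather*}
where $C$ and $\epsilon(t)$ do not depend on $f,v$, and $\epsilon(t)\to0$
as $t\to0$. We let first $\mathcal D(f)\to0$ and then $t\to0$. This gives
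$\|\mathcal D'(f)\|=o(1)$, which is \eqref{EL}, and
$\mathcal D''(f)(v,v)\ge-o(1)$. By \eqref{D2},
\begin{equation}\label{Qbound}
Q_f(v)\le(\mu+o(1))\|v\|_\nu^2\qquad\text{if }\re\langle v,f\rangle_\nu=0 .
\end{equation}

The real linear form on the left of \eqref{dual} is
$$
\ell(v)=\int_S|f|^{q-1}
\big(\re\psi\,\re\bar\omega v+\im\psi\,\im\bar\omega v\big)\,d\sigma .
$$
By hypothesis $\ell(f)=0$. Replacing $v$ by
$v-\re\langle v,f\rangle_\nu f$ therefore leaves $\ell(v)$ unchanged, and
it does not increase $\|v\|_\nu$. Now \eqref{dual} follows from the
Cauchy--Schwarz inequality and \eqref{Qbound}.
\end{proof}

The next proposition is the main step. No $L^q$-integral appears in its
conclusion.

\begin{proposition}\label{key}
Along any centred maximizing sequence we have, for all real $A$ and $B$,
\begin{equation}\label{keyineq}
A^2\langle\alpha f,f\rangle_\nu+B^2\langle\beta f,f\rangle_\nu
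\le\frac r2\Big(\frac{(A+B)^2}{q-1}+(A-B)^2\Big)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Denote the left hand side by $X$, and put
$Y=(A+B)^2/(q-1)+(A-B)^2$. For $1\le j\le d$ and
$\varepsilon\in\{1,\sqrt{-1}\}$ let
$$
\psi_{j,\varepsilon}=A\varepsilon z_j+B\bar\varepsilon\bar z_j,\qquad
v_{j,\varepsilon}=A\varepsilon E_jf+B\bar\varepsilon F_jf .
$$
As $f$ is centred, \eqref{dual} applies to each pair
$(\psi_{j,\varepsilon},v_{j,\varepsilon})$. Since
$\sum_\varepsilon\varepsilon^2=0$, the terms containing $AB$ cancel in the
following two sums, and Proposition \ref{EF} gives
$$
\sum_{j,\varepsilon}\bar\psi_{j,\varepsilon}v_{j,\varepsilon}
=2\big(A^2\alpha f+B^2\beta f\big)\quad\text{on }S,\qquad
\sum_{j,\varepsilon}\|v_{j,\varepsilon}\|_\nu^2\le2X .
$$
The first sum is the boundary function of an element of $\Hn$ with bounded
norm. So \eqref{EL} yields
$$
\sum_{j,\varepsilon}\re\int_S|f|^{q-2}\bar f\,
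\bar\psi_{j,\varepsilon}v_{j,\varepsilon}\,d\sigma=2\mu X+o(1).
$$
Further, $\re\psi_{j,\varepsilon}=(A+B)\re(\varepsilon z_j)$ and
$\im\psi_{j,\varepsilon}=(A-B)\im(\varepsilon z_j)$. By \eqref{sphere},
$$
\sum_{j,\varepsilon}\Big(\frac{(\re\psi_{j,\varepsilon})^2}{q-1}
+(\im\psi_{j,\varepsilon})^2\Big)=rY\quad\text{on }S .
$$
We take square roots in \eqref{dual}, sum over $j$ and $\varepsilon$, and
use the Cauchy--Schwarz inequality for the sum. Since
$\|f\|_{L^q}^q\le\mu$, the result is
$$
2\mu X+o(1)\le\big((\mu+o(1))\,2X\big)^{1/2}(\mu rY)^{1/2}.
$$
Hence every limit point of the bounded nonnegative sequence $X$ is at most
$rY/2$.
\end{proof}

The following criterion will be used in the next two sections. Its last
part follows the method of Bianchi and Egnell \cite{BE}.

\begin{proposition}\label{criterion}
Suppose that $|f(0)|\to1$ along every centred maximizing sequence. Then
$\mu=1$, and there is $\kappa>0$ such that
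\begin{equation}\label{stable}
\|f\|_\nu^2-\|f\|_{L^q}^2\ge\kappa\,\dist(f,\Mn)^2,\qquad f\in\Hn,
\end{equation}
where the distance is taken in $\Hn$.
\end{proposition}

\begin{proof}
Along a centred maximizing sequence we have
$\|f-f(0)\|_\nu^2=1-|f(0)|^2\to0$. So $\mu=1$. By Lemma \ref{centre} and
invariance, $\dist(f,\Mn)\to0$ along every maximizing sequence.

Suppose that \eqref{stable} fails for every $\kappa$. Then there is a
sequence of unit vectors at positive distance from $\Mn$ with
$1-\|f\|_{L^q}^2=o(\dist(f,\Mn)^2)$. It is maximizing, so the distances
tend to zero. For a unit vector,
\begin{equation}\label{distance}
\dist(f,\Mn)^2=1-\sup_{w\in\D}|f(w)|^2h(w,w)^\nu .
\end{equation}
The function under the supremum tends to zero at the boundary of $\D$, as
one sees by approximating $f$ by polynomials. So the supremum is attained,
and by invariance we may assume that this happens at $w=0$. Then the linear
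part of $f$ vanishes. Thus $f=f(0)(1+v)$, where $v$ has only components
with $|\m|\ge2$, and $\dist(f,\Mn)=|f(0)|\,\|v\|_\nu$.

Since $\int v^2d\sigma=0$, we have $Q_1(v)=p\|v\|_{L^2}^2$. The quotient
$(\nu)_\m/(n)_\m$ is a product of $|\m|$ factors
$(\nu+x)/(n+x)\in[0,1)$. If $|\m|\ge2$, one factor has $x=0$ and another
has $x=1$ or $x=-\theta$. By \eqref{norm},
$p\|v\|_{L^2}^2\le\frac{\nu+1}{n+1}\|v\|_\nu^2$. Now $\mathcal D$ and
$\mathcal D'$ vanish at the constant function $1$, so \eqref{D2} gives
$$
\mathcal D(1+v)\ge\Big(p\,\frac{n-\nu}{n+1}+o(1)\Big)\|v\|_\nu^2 .
$$
On the other hand $|f(0)|\to1$ and
$$
|f(0)|^q\,\mathcal D(1+v)=1-\|f\|_{L^q}^q\le p\,(1-\|f\|_{L^q}^2)
=o(\|v\|_\nu^2).
$$
This is a contradiction.
\end{proof}

The supremum in \eqref{distance} is attained, so $\Mn$ is closed. Hence
\eqref{stable} implies that equality holds in \eqref{main} exactly on
$\Mn$.

\section{Sharp restriction: The case $a\le2+2b$}

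\begin{theorem}\label{thm-main}
Let $\D$ be an irreducible bounded symmetric domain with $a\le2+2b$. Let
$\nu$ be any point of the Wallach set with $0<\nu<d/r$, and let
$q=2d/(r\nu)$. Then
$$
\|f\|_{L^q(S)}\le\|f\|_\nu,\qquad f\in\Hn,
$$
with equality if and only if $f=c\,h(\cdot,w)^{-\nu}$ for some $c\in\C$
and $w\in\D$. Moreover the stability estimate \eqref{stable} holds.
\end{theorem}

\begin{proof}
The hypothesis says that $\theta\le1+b$. Therefore each factor
$$
1-\frac\theta{n+x_i}=1-\frac{\theta}{1+b+\theta(r-i)+m_i}
$$
in Lemma \ref{closed} is nonnegative and increasing in $m_i$. It follows
that $\alpha_\m\ge\alpha_0=r/p$ for all $\m$.

Take $A=p$ and $B=p-1$ in Proposition \ref{key}. Then $A+B=q-1$ and
$A-B=1$, so along a centred maximizing sequence
$$
p^2\langle\alpha f,f\rangle_\nu+(p-1)^2\langle\beta f,f\rangle_\nu
\le rp+o(1).
$$
The first term is at least $rp$. Hence
$\langle\beta f,f\rangle_\nu\to0$. For $\m\ne0$ we have
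$\beta_\m\ge\min(1,1/\nu)$, and so $1-|f(0)|^2\to0$. Proposition
\ref{criterion} completes the proof.
\end{proof}

For a real form inside $\D$ the operator $RR^*$ is, up to a constant, the
Berezin transform \cite{OO}, \cite{Z}. On $S$ it is the operator with
kernel $h(z,w)^{-\nu}$, and the theorem determines its norm. This gives a
sharp inequality of Hardy--Littlewood--Sobolev type in arbitrary rank. At
the endpoint $\nu=n$ we get a logarithmic Sobolev inequality for the Hardy
space.

\begin{corollary}
Let $a\le2+2b$, and let $\nu$, $q$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item For all $\varphi\in L^{q'}(S)$,
$$
\lim_{t\uparrow1}\int_S\int_S
\frac{\varphi(w)\overline{\varphi(z)}}{h(tz,w)^{\nu}}\,
d\sigma(w)\,d\sigma(z)\le\|\varphi\|_{L^{q'}}^2,
$$
with equality for constant $\varphi$.
\item For all polynomials $f$ with $\|f\|_{L^2}=1$,
$$
\int_S|f|^2\log|f|^2\,d\sigma\le
\sum_\m\Big(\sum_{i=1}^r\sum_{k=0}^{m_i-1}\frac{n}{n-\theta(i-1)+k}\Big)
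\|f_\m\|_{L^2}^2 .
$$
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm-FK} the limit in (1) equals
$\sum_\m\frac{(\nu)_\m}{(n)_\m}\|\varphi_\m\|_{L^2}^2=\|R^*\varphi\|_\nu^2$,
and $\|R^*\|=\|R\|=1$. For (2), note that all $\nu$ near $n$ lie in the
continuous part of the Wallach set. The inequality
$\log\|f\|_{L^{2n/\nu}}^2\le\log\|f\|_\nu^2$ holds for such $\nu<n$ and is
an equality at $\nu=n$. Comparing the left derivatives at $\nu=n$ by means
of \eqref{norm} gives (2).
\end{proof}

\section{Sharp restriction: The minimal representation of $SO_0(2,5)$}

If $a>2+2b$, then $\alpha_\m$ is no longer smallest at $\m=0$. In the case
treated in this section Proposition \ref{key} still forces a maximizing
sequence into an explicit neighbourhood of the constants. There we use the
following estimate, which holds on any domain.

\begin{lemma}\label{split}
Let $q\ge3$, $f\in\Hn$ and $v=f-f(0)$. Then
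$$
\big(\|f\|_{L^q}^q-|f(0)|^q\big)^{\frac1{q-2}}
\le|f(0)|\,\big(p^2\|v\|_{L^2}^2\big)^{\frac1{q-2}}
+\big(\|v\|_{L^q}^q\big)^{\frac1{q-2}} .
$$
\end{lemma}

\begin{proof}
By continuity we may assume that $f$ is a polynomial. For a polynomial $U$
in one variable and $l\ge2$, Green's formula gives the Hardy--Stein
identity
$$
\frac1{2\pi}\int_0^{2\pi}|U(e^{it})|^l\,dt=|U(0)|^l
+\frac{l^2}{2\pi}\int_{|\zeta|<1}|U|^{l-2}|U'|^2\log\frac1{|\zeta|}\,
d^2\zeta ,
$$
where $d^2\zeta$ is area measure. We apply it to $\zeta\mapsto f(\zeta z)$
and $\zeta\mapsto v(\zeta z)$, which have the same derivative, and
integrate over $z\in S$. In terms of the positive measure
$$
dM(\zeta,z)=\frac2\pi\,\Big|\frac{\partial}{\partial\zeta}v(\zeta z)\Big|^2
\log\frac1{|\zeta|}\,d^2\zeta\,d\sigma(z)
$$
we obtain $\int dM=\|v\|_{L^2}^2$ and
$$
\|f\|_{L^q}^q-|f(0)|^q=p^2\!\int|f(\zeta z)|^{q-2}dM,\qquad
\|v\|_{L^q}^q=p^2\!\int|v(\zeta z)|^{q-2}dM .
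$$
The lemma is now the triangle inequality for $f=f(0)+v$ in $L^{q-2}(M)$.
\end{proof}

\begin{theorem}\label{thm-so25}
Let $\D$ be the Lie ball of dimension $5$ and let $\nu=3/2$. Then
$$
\|f\|_{L^{10/3}(S)}\le\|f\|_\nu,\qquad f\in\Hn,
$$
with equality if and only if $f\in\Mn$. Moreover \eqref{stable} holds.
\end{theorem}

\begin{proof}
Here $r=2$, $b=0$, $\theta=\nu=3/2$, $n=5/2$, $p=5/3$ and $q=10/3$. The
signatures occurring in $\Hn$ are $\m=(k,0)$, $k\ge0$, and we index them by
$k$. We have $x_1=k$, $\nu+x_2=0$ and $c_\m(1)=(k+3)/(k+\frac32)$. Hence
$$
\alpha_k=1+\frac1{2k+5},\qquad\beta_k=1-\frac1{2k+1},\qquad
\|f_k\|_{L^2}^2=\frac3{2k+3}\,\|f_k\|_\nu^2 .
$$
Consider a centred maximizing sequence and put $v=f-f(0)$. Pass to any
subsequence along which
$$
\|v\|_\nu^2=1-|f(0)|^2\to t,\qquad\|v\|_{L^2}^2\to\lambda .
$$
By Proposition \ref{criterion} it suffices to prove that $t=0$.

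We use Proposition \ref{key} twice. For $(A,B)=(2,1)$ the right hand side
of \eqref{keyineq} is $\frac{34}7+o(1)$. The number
$$
4\alpha_k+\beta_k-\frac{34}7=\frac17+\frac4{2k+5}-\frac1{2k+1}
$$
equals $-\frac2{35}$ for $k=0$ and is at least $\frac17$ for $k\ge1$.
Therefore
\begin{equation}\label{t-bound}
t\le\tfrac25\,(1-t).
\end{equation}
For $(A,B)=(5,2)$ the right hand side is $30+o(1)$. The number
$$
25\alpha_k+4\beta_k-30=-1+\frac{25}{2k+5}-\frac4{2k+1}
$$
vanishes for $k=0$. For $k\ge1$ it is at least $-1+\frac{11}{2k+3}$, since
after clearing denominators this inequality reads $40k^2+4k-40\ge0$.
Therefore
\begin{equation}\label{l-bound}
\lambda\le\tfrac3{11}\,t .
\end{equation}

Next we pass to the limit in Lemma \ref{split}. By the definition of $\mu$
we have $\|v\|_{L^q}^q\le\mu\|v\|_\nu^q$. With \eqref{l-bound} we get
$$
\big(\mu-(1-t)^{5/3}\big)^{3/4}
\le(1-t)^{1/2}\big(\tfrac{25}{33}\,t\big)^{3/4}+\mu^{3/4}\,t^{5/4}.
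$$
After division by $\mu^{3/4}$ and use of $\mu\ge1$, we see that the same
inequality holds with $\mu$ replaced by $1$. By the mean value theorem,
$1-(1-t)^{5/3}\ge\frac53\,t\,(1-t)^{2/3}$. Suppose that $t>0$. Dividing by
$t^{3/4}(1-t)^{1/2}$ and using \eqref{t-bound} we obtain
$$
\Big(\frac53\Big)^{3/4}\le\Big(\frac{25}{33}\Big)^{3/4}
+\Big(\frac25\Big)^{1/2}.
$$
But the left hand side is larger than $1.46$, while the two terms on the
right are smaller than $0.82$ and $0.64$. Hence $t=0$.
\end{proof}

\section{Fourier extension from cones: The unbounded case}

Let now $\D$ be of tube type, so that $b=0$ and $\C^d$ is the
complexification of a simple Euclidean Jordan algebra $J$ with unit $e$.
Let $\Omega\subset J$ be the symmetric cone and $\det$ the Jordan
determinant. We write $x\cdot\xi$ for the trace form, extended bilinearly,
and $dx$ for the corresponding Lebesgue measure. For the facts recalled
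below see \cite{RV} and \cite[Chapters VII, X, XIII]{FKb}.

For $\nu$ in the Wallach set the Riesz measure $\rho_\nu$ is the positive
measure on $\overline\Omega$ defined by
$$
\int e^{-y\cdot\xi}\,d\rho_\nu(\xi)=\det(y)^{-\nu},\qquad y\in\Omega .
$$
If $\nu=k\theta$ with $1\le k<r$, it is carried by the elements of rank
$k$. If $\nu>(r-1)\theta$, it equals
$\Gamma_\Omega(\nu)^{-1}\det(\xi)^{\nu-n}d\xi$ on $\Omega$, where
$$
\Gamma_\Omega(\nu)=(2\pi)^{(d-r)/2}\prod_{i=1}^r\Gamma(\nu-\theta(i-1)).
$$
The Fourier extension operator is
$$
\mathcal E\varphi(x)=\int e^{ix\cdot\xi}\varphi(\xi)\,d\rho_\nu(\xi),
\qquad x\in J .
$$
For $\varphi\in L^2(\rho_\nu)$ it is defined as a tempered distribution.

\begin{lemma}\label{cayley}
There is a unitary map $\varphi\mapsto f$ from $L^2(\rho_\nu)$ onto $\Hn$
such that
$$
\int_J|\mathcal E\varphi|^q\,dx=C_J\|f\|_{L^q(S)}^q,\qquad
C_J=2^d\int_J|\det(e-ix)|^{-2n}\,dx .
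$$
It maps the set of functions $c\,e^{-\zeta\cdot\xi}$, with $c\in\C$ and
$\zeta\in\Omega+iJ$, onto $\Mn$.
\end{lemma}

\begin{proof}
The Laplace transform
$\mathcal L\varphi(\zeta)=\int e^{-\zeta\cdot\xi}\varphi(\xi)\,d\rho_\nu(\xi)$
is unitary from $L^2(\rho_\nu)$ onto the space of holomorphic functions on
$\Omega+iJ$ with reproducing kernel $\det(\zeta+\bar\zeta')^{-\nu}$. The
Cayley transform $z(\zeta)=(\zeta-e)(\zeta+e)^{-1}$ maps $\Omega+iJ$ onto
$\D$, and
$$
h(z(\zeta),z(\zeta'))=\frac{2^r\det(\zeta+\bar\zeta')}
{\det(\zeta+e)\,\overline{\det(\zeta'+e)}} .
$$
Hence the relation
$\mathcal L\varphi(\zeta)=2^{r\nu/2}\det(\zeta+e)^{-\nu}f(z(\zeta))$
defines a unitary map under which reproducing kernels correspond to
multiples of reproducing kernels.

The map $x\mapsto z(-ix)$ identifies $J$ with a subset of full measure in
$S$. Under it $\sigma$ becomes the probability measure proportional to
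$|\det(e-ix)|^{-2n}dx$. If $f$ is a polynomial, then $\varphi$ is a
polynomial times $e^{-e\cdot\xi}$, and
$\mathcal E\varphi(x)=\mathcal L\varphi(-ix)$ pointwise. Since $\nu q=2n$,
the identity follows for such $f$. It follows in general by density and
Proposition \ref{bounded}.
\end{proof}

The constant $C_J$ is evaluated in Appendix 1. Real symmetric matrices have
$a=1$ and $n=(r+1)/2$, and complex Hermitian matrices have $a=2$ and
$n=r$. So Theorem \ref{thm-main} and Lemma \ref{cayley} give the following
result.

\begin{theorem}\label{thm-fourier}
Let $J$ be the space of real symmetric or of complex Hermitian $r\times r$
matrices. Let $\nu\in(0,n)$ be in the Wallach set, and let $q=2n/\nu$.
Then
$$
\int_J|\mathcal E\varphi|^q\,dx\le\frac{(2\pi)^d}{\Gamma_\Omega(n)}\,
\|\varphi\|_{L^2(\rho_\nu)}^q ,
$$
with equality if and only if $\varphi(\xi)=c\,e^{-\zeta\cdot\xi}$ for some
$c\in\C$ and $\zeta\in\Omega+iJ$. In particular this holds for the cone of
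positive semidefinite matrices of rank $k$, $1\le k<r$, with
$q=2(r+1)/k$ in the real case and $q=2r/k$ in the complex case.
\end{theorem}

For $r=2$ and $k=1$ these cones are the light cones in $\R^{1+2}$ and
$\R^{1+3}$, and we recover the results of \cite{Fo}. For the next light
cone we use Theorem \ref{thm-so25}.

\begin{theorem}\label{thm-wave}
For $\varphi\in L^2(\R^4,d\eta/|\eta|)$ let
$$
u(t,y)=\int_{\R^4}e^{i(t|\eta|+\sum_jy_j\eta_j)}\,\varphi(\eta)\,
\frac{d\eta}{|\eta|}.
$$
Then
$$
\int_{\R^{1+4}}|u|^{10/3}\,dt\,dy\le\frac{(2\pi)^{19/3}}3
\Big(\int_{\R^4}|\varphi|^2\,\frac{d\eta}{|\eta|}\Big)^{5/3}.
$$
Equality holds if and only if
$\varphi(\eta)=c\exp(-\zeta_0|\eta|-\sum_j\zeta_j\eta_j)$, where
$c,\zeta_0\in\C$ and $\zeta=(\zeta_1,\dots,\zeta_4)\in\C^4$ satisfy
$|\re\zeta|<\re\zeta_0$.
\end{theorem}

\begin{proof}
The Lie ball of dimension $5$ corresponds to $J=\R\times\R^4$ with
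$\det(t,y)=t^2-|y|^2$. The measure $\rho_{3/2}$ is a multiple of the
Lorentz invariant measure $d\eta/|\eta|$ on the cone
$\{(|\eta|,\eta)\}$. So Theorem \ref{thm-so25} and Lemma \ref{cayley} show
that the stated functions are exactly the maximizers. The value of the
constant is computed in Appendix 1.
\end{proof}

Putting $\varphi=(2\pi)^{-4}|\eta|\,\widehat{u_0}$ gives
\eqref{wave-intro}, because then
$\int|\varphi|^2d\eta/|\eta|=(2\pi)^{-4}\|u_0\|_{\dot H^{1/2}}^2$. By Lemma
\ref{cayley} the stability estimate \eqref{stable} also carries over to
Theorems \ref{thm-fourier} and \ref{thm-wave}.

\begin{remark}
Theorem \ref{thm-wave} concerns the one-sheeted cone, that is, waves of
positive energy. It makes no claim about the sharp constant for sums of
waves of positive and negative energy.
\end{remark}

\begin{remark}
For the light cone in $\R^{1+s}$ we have $q=2(s+1)/(s-1)$, and $\alpha_k$
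and $\beta_k$ tend to $1$ as $k\to\infty$. Taking $A=B$ in \eqref{keyineq}
shows that a centred maximizing sequence cannot escape entirely to high
$K$-types when $q>3$, that is, when $s\le4$. For $s\ge5$ no choice of $A$
and $B$ excludes this, and a further idea is needed.
\end{remark}

\section*{Appendix 1: Evaluation of the constants}

The function $\det(e-ix)^{-n}$ is the Fourier transform of the function
equal to $\Gamma_\Omega(n)^{-1}e^{-e\cdot\xi}$ on $\Omega$ and to zero
elsewhere. By Plancherel's theorem,
$$
C_J=\frac{2^d(2\pi)^d}{\Gamma_\Omega(n)^2}\int_\Omega e^{-2e\cdot\xi}\,d\xi
=\frac{2^d(2\pi)^d}{\Gamma_\Omega(n)}\det(2e)^{-n}
=\frac{(2\pi)^d}{\Gamma_\Omega(n)} .
$$

For $J=\R\times\R^4$ we have
$\Gamma_\Omega(5/2)=(2\pi)^{3/2}\,\Gamma(5/2)$, and so
$2^{5/2}C_J=256\pi^3/3$. The trace form is twice the Euclidean inner
product, so $dx=2^{5/2}dt\,dy$. We have $d\rho_{3/2}=\gamma\,d\eta/|\eta|$
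with
$$
\gamma^{-1}=\int_{\R^4}e^{-2|\eta|}\,\frac{d\eta}{|\eta|}=\frac{\pi^2}2 .
$$
Thus $\mathcal E\varphi(t,y)=\gamma\,u(2t,2y)$, and the constant in Theorem
\ref{thm-wave} is
$$
2^{5/2}\,C_J\,\gamma^{-5/3}
=\frac{256\pi^3}3\Big(\frac{\pi^2}2\Big)^{5/3}=\frac{(2\pi)^{19/3}}3 .
$$

\section*{Appendix 2: The irreducible bounded symmetric domains}

The last column of the table shows for which points $\nu\in(0,d/r)$ of the
Wallach set \eqref{main} is proved in this paper. On every domain it also
holds when $p=d/(r\nu)$ is an integer, because then
$\|f^p\|_{p\nu}\le\|f\|_\nu^p$. The other cases are not decided here.

\medskip
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
$\mathfrak g$ & rank & $a$ & $b$ & values of $\nu$\\
\hline
$\mathfrak{su}(r,r+b)$ & $r$ & $2$ & $b$ & all\\
$\mathfrak{sp}(r,\R)$, $r\ge2$ & $r$ & $1$ & $0$ & all\\
$\mathfrak{so}^*(4r+2)$, $r\ge2$ & $r$ & $4$ & $2$ & all\\
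$\mathfrak e_{6(-14)}$ & $2$ & $6$ & $4$ & all\\
$\mathfrak{so}(2,d)$, $d=3,4$ & $2$ & $d-2$ & $0$ & all\\
\hline
$\mathfrak{so}(2,5)$ & $2$ & $3$ & $0$ & $\nu=3/2$\\
\hline
$\mathfrak{so}(2,d)$, $d\ge6$ & $2$ & $d-2$ & $0$ & none\\
$\mathfrak{so}^*(4r)$, $r\ge2$ & $r$ & $4$ & $0$ & none\\
$\mathfrak e_{7(-25)}$ & $3$ & $8$ & $0$ & none\\
\hline
\end{tabular}
\end{center}
\medskip

\end{document}
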